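# Positivity of the quantum capacity is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a finite-dimensional memoryless quantum channel can transmit quantum information at a positive rate. From a Turing machine we compute a channel with Kraus operators over $\mathbb Q(i)$. If the machine halts, the channel has positive quantum capacity. Otherwise even its private capacity is zero. It follows that no computable number of channel uses suffices to detect quantum capacity, and that one-way distillability of bipartite states is undecidable.

## 1. Introduction

A classical memoryless channel has zero capacity exactly when its output is independent of its input. No comparable test is known for the quantum capacity $Q$ or the private capacity $P$ of a quantum channel. Whether such asymptotic properties are decidable at all is a long-standing question [2, 3, 5].

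### Previous results

- Cubitt, Elkouss, Matthews, Ozols, Pérez-García and Strelchuk [3] showed that for every $m$ some channel has $Q>0$ although $m$ uses have zero coherent information. This leaves open both decidability and a computable, channel-dependent bound on $m$.
- Elkouss and Pérez-García [4] proved uncomputability of capacity for channels *with memory*.
- Bhattacharyya, Mehta and Zhao [5] proved that estimating $Q$ is QMA-hard for memoryless channels given by circuits. They also proved undecidability for a restricted entanglement-assisted, one-shot, zero-error classical capacity. They left undecidability of $Q$ open.
- Zhu and Wang [6] found a sufficient criterion for $Q=P=0$ that goes beyond antidegradable and PPT channels. Hirche [7] related it to estimation-theoretic channel orders.

### New results

Call a channel *rational* if it is given by finitely many Kraus matrices with entries in $\mathbb Q(i)$.

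**Theorem 1.** There is an algorithm that maps each Turing machine $\mathsf M$ to a rational channel $\mathcal K_{\mathsf M}$ such that:

- if $\mathsf M$ halts on the empty input, then $P(\mathcal K_{\mathsf M})\ge Q(\mathcal K_{\mathsf M})>0$;
- otherwise, $P(\mathcal K_{\mathsf M})=Q(\mathcal K_{\mathsf M})=0$.

Deciding $Q>0$ and deciding $P>0$ for rational channels are both RE-complete.

These are the ordinary unassisted capacities with vanishing error.

**Corollary 2.**

1. The rational channels with $Q=0$ are not recursively enumerable. Hence no effective family of sufficient criteria captures all zero-capacity channels. The same holds for $P$.
2. There is no computable function $f$ such that every rational channel $\mathcal K$ with $Q(\mathcal K)>0$ has positive coherent information on at most $f(\mathcal K)$ uses.
3. Positivity of one-way distillable entanglement, and of one-way distillable key, is undecidable for bipartite density matrices over $\mathbb Q(i)$.
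4. The completely less noisy order is undecidable, even for channels with classical input.

Theorem 1 rules out approximating $Q$ within any multiplicative factor. It does not rule out approximation within a prescribed additive error, because the positive capacities we produce can be extremely small. The constant-gap conjecture of [5] therefore remains open.

### Method

One step resembles the successive decoding of Yard, Devetak and Hayden [1]. Their receiver decodes one quantum stream first, then uses it as quantum side information to decode a second stream.

We put two quantum streams, entangled with each other, inside a single channel. Block coding on the first stream supplies side information of arbitrarily large dimension, although the channel is fixed. We design the second stream to be useful only if that side information encodes a good entangled strategy for a given nonlocal game. The theorem MIP\*=RE [8] then gives undecidability.

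The first stream uses a symmetric channel, as in [9, 10]. Replacing a large helper channel by many uses of a small one also appears in [6].

Section 3 turns a comparison of two arbitrary channels into a question about positive capacity. Section 4 expresses the comparison as a quadratic matrix inequality. Sections 5 and 6 encode a game in such an inequality.

## 2. Conventions and cited results

All spaces are finite-dimensional and entropies are in nats. Matrices carry the inner product $\langle x,y\rangle=\operatorname{tr}x^\dagger y$ and its norm $\|x\|$. The complementary channel of $\mathcal N$ is $\mathcal N^c$. For a pure state on $RCC'$,

$$I(R;C)+I(R;C')=2H(R).\tag{1}$$

**(F1) Capacity formulas** (Lloyd, Shor, Devetak; see [11]). Let $B,E$ be the outputs of $\mathcal N,\mathcal N^c$. Let $Q^{(1)}(\mathcal N)$ be the maximum, over pure states on reference $R$ and input $A$, of the coherent information

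$$I(R;B)-H(R)=\tfrac12[I(R;B)-I(R;E)].$$

Then $Q(\mathcal N)=\sup_m \frac1mQ^{(1)}(\mathcal N^{\otimes m})$. Also $P(\mathcal N)=\sup_m\frac1m\sup[I(R;B^m)-I(R;E^m)]$, where the inner supremum is over states with $R$ classical. Moreover $0\le Q\le P$.

**(F2) Decoupling** [12]. Apply a Haar-random unitary to the part $C_1C_2$ of any state on $RC_1C_2$, and call the result $\omega$. Then

$$\mathbb E\,\|\omega_{RC_2}-\omega_R\otimes\omega_{C_2}\|_1^2\le 2|R||C_2|/|C_1|.$$

A *game* consists of disjoint finite question sets $\mathcal Q_A,\mathcal Q_B$, an answer set $[k]=\{1,\dots,k\}$ with $k\ge2$, a rational distribution $\mu$ on $\mathcal Q_A\times\mathcal Q_B$, and a predicate $V(a,b|q,r)\in\{0,1\}$. Put $\mathcal Q=\mathcal Q_A\sqcup\mathcal Q_B$.

A *strategy of dimension $d$* consists of a $d\times d$ matrix $\psi$ with $\|\psi\|=1$ and a projective measurement $(p_{q,a})_{a\in[k]}$ on $\mathbb C^d$ for each $q\in\mathcal Q$. It wins with probability

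$$\sum_{q,r,a,b}\mu(q,r)V(a,b|q,r)\,\langle p_{q,a}\psi,\ \psi p_{r,b}\rangle .$$

This is the usual tensor-product model, with the state written as a matrix and the second player's projections transposed. The *value* of the game is the supremum of the winning probability over all dimensions.

**(F3) MIP\*=RE** [8]. From a Turing machine one can compute a game whose value is $1$ if the machine halts on the empty input, and at most $1/2$ otherwise.

## 3. From channel comparison to capacity

For channels $\mathcal B:A\to B$ and $\mathcal E:A\to E$, write $\mathcal B\preceq\mathcal E$ if

$$I(R;BF)\le I(R;EF)\quad\text{for all systems }R,F\text{ and all states on }RAF.\tag{2}$$

This is the completely less noisy order of [13]. We include proofs of its basic properties.

**Lemma 3.**

(a) The following are equivalent:

- (i) $\mathcal B\preceq\mathcal E$;
- (ii) inequality (2) holds whenever $R$ is a uniform classical bit;
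- (iii) for every $F$, the function $h_F=H(BF)-H(EF)$ is convex on states of $AF$.

(b) If $\mathcal B_1\preceq\mathcal E_1$ and $\mathcal B_2\preceq\mathcal E_2$, then $\mathcal B_1\otimes\mathcal B_2\preceq\mathcal E_1\otimes\mathcal E_2$. In particular, $\mathcal N\preceq\mathcal N^c$ implies $P(\mathcal N)=Q(\mathcal N)=0$.

*Proof.* (a) Clearly (i) implies (ii). Condition (ii) is midpoint convexity of the continuous function $h_F$, so it implies (iii).

Assume (iii). The function $h_{FR}$ is invariant under unitaries on $R$. Averaging over them replaces $\rho_{AFR}$ by $\rho_{AF}\otimes\mathbb 1/|R|$. Convexity gives $h_F(\rho_{AF})\le h_{FR}(\rho_{AFR})$, which is (2).

(b) We have $I(R;B_1B_2F)\le I(R;E_1B_2F)\le I(R;E_1E_2F)$. The last claim follows from (F1). ∎

**Theorem 4.** From rational channels $\mathcal B,\mathcal E$ with a common input one can compute a rational channel $\mathcal K$ with the following properties. If $\mathcal B\preceq\mathcal E$, then $\mathcal K\preceq\mathcal K^c$, so $P(\mathcal K)=Q(\mathcal K)=0$. Otherwise $Q(\mathcal K)>0$.

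*Proof.* **Step 1: making the pair complementary.** Let $B',E'$ be the environments of $\mathcal B,\mathcal E$, and let $D$ be an extra input qubit. Define a channel $\mathcal N$ on $AD$ using a fair coin that is announced to both the receiver and the environment.

- On heads, apply the dilation of $\mathcal B$. The receiver gets $B$ and the environment gets $B'D$.
- On tails, apply the dilation of $\mathcal E$. The receiver gets $E'D$ and the environment gets $E$.

Write $\hat B,\hat E$ for the outputs of $\mathcal N,\mathcal N^c$. For any state on $RADF$,

$$2[I(R;\hat BF)-I(R;\hat EF)]=[I(R;BF)-I(R;EF)]+[I(R;E'DF)-I(R;B'DF)].\tag{3}$$

If $G$ purifies the state, then (1) shows that the last bracket equals $I(R;BG)-I(R;EG)$. Thus $\mathcal B\preceq\mathcal E$ implies $\mathcal N\preceq\mathcal N^c$.

If $\mathcal B\not\preceq\mathcal E$, choose a violation of (2) in which $R$ is a classical bit, and put a copy of $R$ in $D$. Both terms of the last bracket then equal $H(R)$, so (3) is positive. Hence

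$$\mathcal B\preceq\mathcal E\iff\mathcal N\preceq\mathcal N^c.$$

**Step 2: the side stream.** Let $\mathcal S_d$ be the channel with two $d$-dimensional inputs in which an announced fair coin selects one input for the receiver. The other input goes to the environment. Define

$$\mathcal K=\mathcal N\otimes\mathcal S_2.$$

This channel is rational: complements of rational channels are rational, and $1/2=|(1+i)/2|^2$.

Up to relabelling the coin, $\mathcal S_2^c=\mathcal S_2$. So if $\mathcal B\preceq\mathcal E$, Lemma 3(b) gives $\mathcal K\preceq\mathcal K^c$.

Otherwise, take a state for which (3) is positive. Purify it by $G$, and embed both $F$ and $G$ in $\mathbb C^d$ for some $d$. Send $AD$ through $\mathcal N$ and $FG$ through $\mathcal S_d$. By (1), the coherent information is

$$\tfrac12I(R;\hat BF)+\tfrac12I(R;\hat BG)-H(R)=\tfrac12[I(R;\hat BF)-I(R;\hat EF)]>0.\tag{4}$$

**Step 3: decoding the side stream first.** Fix $d$ and let $m$ be large and odd. Encode $\mathbb C^d$ into $m$ qubits by a Haar-random isometry.

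Let $T\subseteq[m]$ satisfy $|T|\ge m/2+m^{1/4}$. Apply (F2) to an encoded maximally entangled state, with $C_1$ the qubits in $T$. The bound is at most $2d\cdot4^{-m^{1/4}}$. By Uhlmann's theorem there is a decoder acting on $T$ whose expected entanglement fidelity tends to $1$, uniformly in $T$.

Such sets $T$ make up a fraction $1-O(m^{-1/4})$ of all sets with $|T|>m/2$. We can therefore fix isometries and decoders whose entanglement fidelity, averaged over all sets with $|T|>m/2$, tends to $1$. Since $d$ is fixed, the averaged decoded channel tends to the identity.

Use this code to encode $F$ into the first inputs of $\mathcal S_2^{\otimes m}$, and $G$ into the second inputs. The receiver obtains the first inputs on a uniformly random known set $T$, and the second inputs on its complement. If $|T|>m/2$ he decodes $F$, and otherwise he decodes $G$. He records which case occurred and discards everything else.

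The resulting channel tends to $\mathcal S_d$. By (4), continuity and data processing, $Q^{(1)}(\mathcal N\otimes\mathcal S_2^{\otimes m})>0$ for some $m$. Feeding fixed pure states into $m-1$ further copies of $\mathcal N$ gives $Q^{(1)}(\mathcal K^{\otimes m})>0$. Hence $Q(\mathcal K)>0$. ∎

## 4. An exact quadratic test for the order

Let $L_\alpha x=\alpha x$ and $R_\beta x=x\beta$. For positive definite $\alpha,\beta$, define

$$\Gamma(\alpha,\beta;x)=\langle x,(L_\alpha+R_\beta)^{-1}x\rangle.$$

We use three elementary properties.

- $\Gamma$ is nonincreasing in $\alpha$ and $\beta$ in the operator order, and homogeneous of degree $-1$ in $(\alpha,\beta)$.
- $\Gamma(\alpha,\beta;x)=\Gamma(\beta,\alpha;x^\dagger)$.
- $\Gamma(\bigoplus_j\alpha_j,\bigoplus_l\beta_l;x)=\sum_{j,l}\Gamma(\alpha_j,\beta_l;x_{jl})$, where the $x_{jl}$ are the blocks of $x$.

Fix a finite alphabet $\mathcal Z$. A *pencil* is a family $M=(m_z)_{z\in\mathcal Z}$ of positive definite matrices of one size. It is *scalar* if that size is $1$. For a tuple of matrices $X=(X_z)$, put $M(X)=\sum_zm_z\otimes X_z$. A pencil is *normalized* if every $m_z$ has trace $1$. We identify a normalized pencil with the channel that measures $z$ and prepares $m_z$.

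A *test* is a triple $(\rho,\rho',X)$ of tuples of $d\times d$ matrices, for any $d$, with all $\rho_z,\rho'_z$ positive definite. The $X_z$ need not be Hermitian. The test is *balanced* if $\sum_zX_z=0$. For a given test, write

$$\Gamma[M]=\Gamma(M(\rho),M(\rho');M(X)).$$

Then $\Gamma[M\oplus M']=\Gamma[M]+\Gamma[M']$, and $\Gamma[cM]=c\,\Gamma[M]$ for $c>0$.

**Theorem 5.** Let $\mathcal B,\mathcal E$ be normalized pencils, and put $\Delta(\rho,\rho';X)=\Gamma[\mathcal E]-\Gamma[\mathcal B]$. Then $\mathcal B\preceq\mathcal E$ if and only if $\Delta\ge0$ on all balanced tests.

Deriving the order from a quadratic comparison is the approach of [6, 7]. Our reduction also needs the converse.

*Proof.* **An invariance.** For any matrix $y$,

$$\Delta(\rho,\rho';X+\rho y+y\rho')=\Delta(\rho,\rho';X),\tag{5}$$

where $(\rho y+y\rho')_z=\rho_zy+y\rho'_z$. Indeed,

$$M(\rho y+y\rho')=(L_{M(\rho)}+R_{M(\rho')})(\mathbb 1\otimes y).$$

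For normalized $M$, the substitution therefore changes $\Gamma[M]$ by

$$\sum_z\big(2\operatorname{Re}\langle y,X_z\rangle+\langle y,\rho_zy+y\rho'_z\rangle\big),$$

which does not depend on $M$. This proves (5).

The equation $\sum_z(X_z+\rho_zy+y\rho_z')=0$ always has a solution $y$. So $\Delta\ge0$ on balanced tests if and only if $\Delta\ge0$ on all tests.

**The Hessian.** The function $h_F$ depends only on the diagonal blocks $\rho_z=\langle z|\rho_{AF}|z\rangle$. It equals

$$h(\rho)=\operatorname{tr}\mathcal E(\rho)\ln\mathcal E(\rho)-\operatorname{tr}\mathcal B(\rho)\ln\mathcal B(\rho).$$

This expression is continuous and homogeneous of degree one on positive semidefinite tuples. Thus $h_F$ is convex exactly when the second derivative $h''(\rho;Y)$ is nonnegative for every positive definite tuple $\rho$ and every Hermitian direction $Y$.

In an eigenbasis of $\alpha$, with eigenvalues $a_j$, the second derivative of $\operatorname{tr}\alpha\ln\alpha$ in a Hermitian direction $x$ is

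$$\sum_{j,l}|x_{jl}|^2\,\frac{\ln a_j-\ln a_l}{a_j-a_l}=\int_0^1\sum_{j,l}\frac{|x_{jl}|^2}{ua_j+(1-u)a_l}\,du,$$

with the usual limit when $a_j=a_l$. Consequently

$$h''(\rho;Y)=\int_0^1\Delta(u\rho,(1-u)\rho;Y)\,du.\tag{6}$$

Together with Lemma 3(a), this proves the "if" direction.

**The converse.** Suppose $\Delta(\rho,\rho';X)<0$. The function

$$\Delta_u=\Delta(u\rho,(1-u)\rho';X)$$

extends continuously to $[0,1]$ and is negative near $u=1/2$. We construct a Hessian that gives most of its weight to this region.

The functions $u/(ut+1-u)$, for $t>0$, span a dense subspace of real $L^2[0,1]$. To see this, suppose $g$ is orthogonal to all of them. Expanding around $t=1$ gives $\int_0^1u^{j+1}g(u)\,du=0$ for every $j\ge0$, so $g=0$.

By approximating the indicator of a small interval around $1/2$, we obtain real $w_1,\dots,w_N$ and positive $t_1,\dots,t_N$ such that

$$\varphi(u)=\sum_j\frac{w_ju}{ut_j+1-u}\quad\text{satisfies}\quad\int_0^1\varphi(u)^2\Delta_u\,du<0.$$

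Adjoin a register with orthonormal basis $|0\rangle,|{*}\rangle,|1\rangle,\dots,|N\rangle$. Define Hermitian tuples

$$\begin{aligned}
\omega&=\rho\otimes|0\rangle\langle0|+\rho'\otimes\Big(|{*}\rangle\langle{*}|+\sum_jt_j|j\rangle\langle j|\Big),\\
W&=\sum_jw_j\big(X\otimes|0\rangle\langle j|+X^\dagger\otimes|j\rangle\langle0|\big),\\
Y&=\rho'\otimes\sum_j\big(|j\rangle\langle{*}|+|{*}\rangle\langle j|\big),
\end{aligned}$$

and the matrix

$$y_u=\mathbb 1\otimes\sum_j\left(\frac{|j\rangle\langle{*}|}{ut_j+1-u}+\frac{|{*}\rangle\langle j|}{u+(1-u)t_j}\right).$$

Direct multiplication gives $u\,\omega y_u+(1-u)\,y_u\omega=Y$ and

$$X_u:=uWy_u+(1-u)y_uW=\varphi(u)\,X\otimes|0\rangle\langle{*}|+\varphi(1-u)\,X^\dagger\otimes|{*}\rangle\langle0|.$$

For small $\epsilon$, the tuple $\omega_\epsilon=\omega+\epsilon W$ is positive definite. Apply (6), and then (5) with $y=-y_u$:

$$h''(\omega_\epsilon;Y)=\epsilon^2\int_0^1\Delta(u\omega_\epsilon,(1-u)\omega_\epsilon;X_u)\,du.$$

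As $\epsilon\to0$, the integrand converges uniformly in $u$. By the block and adjoint properties of $\Gamma$, its limit is

$$\varphi(u)^2\Delta_u+\varphi(1-u)^2\Delta_{1-u}.$$

The integral of this limit is negative. Hence $h$ is not convex, and $\mathcal B\not\preceq\mathcal E$. ∎

## 5. Encoding a game in a quadratic inequality

Define

$$\Pi(\alpha,\beta;x)=3\Gamma(2\alpha,\beta;x)+3\Gamma(\alpha,2\beta;x)-4\Gamma(\alpha,\beta;x).$$

The operators $L_\alpha$ and $R_\beta$ commute. For $l,r>0$,

$$\frac3{2l+r}+\frac3{l+2r}-\frac4{l+r}=\frac{(l-r)^2}{(l+r)(2l+r)(l+2r)}\ge\frac49\,\frac{(l-r)^2}{(l+r)^3}.\tag{7}$$

Thus $\Pi\ge0$, with equality exactly when $\alpha x=x\beta$. The next lemma draws a conclusion from approximate equality. Its constants do not depend on the dimension or on condition numbers.

**Lemma 6.** Let $\sigma,\alpha,\beta$ be positive definite, with $\kappa^{-2}\sigma\le\alpha\le\kappa^2\sigma$ for some $\kappa\ge1$. Put $\xi=(L_\sigma+R_\beta)^{-1/2}x$. Suppose that $0<\delta\le1$ and

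$$\|\xi\|\le1,\qquad\Pi(\sigma,\beta;x)\le\delta^2,\qquad\Pi(\alpha,\beta;x)\le\delta^2.$$

Then for real $t$ with $|t|\le5$,

$$\|\sigma^{-it}\alpha^{it}\xi-\xi\|\le80\kappa\sqrt\delta.$$

*Proof.* Put $L_1=L_\sigma$ and $L_2=L_\alpha$. For $j=1,2$, define

$$J_j=L_j+R_\beta,\qquad\xi_j=J_j^{-1/2}x,\qquad\Theta_j=(L_j-R_\beta)J_j^{-1}.$$

Thus $\xi_1=\xi$. By (7), $\|\Theta_j\xi_j\|\le\frac32\delta$.

We first show that $\xi_1$ and $\xi_2$ are close. Let $\Omega=J_2^{-1/2}J_1^{1/2}$, so that $\Omega\xi_1=\xi_2$. Since $\kappa^{-2}J_1\le J_2\le\kappa^2J_1$, both $\Omega$ and $\Omega^{-1}$ have operator norm at most $\kappa$. In particular $\|\xi_j\|\le\kappa$.

Consider the self-adjoint operators

$$C_j=(2R_\beta)^{1/2}J_j^{-1/2}=(1-\Theta_j)^{1/2}.$$

Since $|1-\sqrt{1-s}|\le|s|$ on $[-1,1]$, we have $\|(1-C_j)\xi_j\|\le\frac32\delta$. Since $R_\beta$ commutes with both $J_j$, we have $C_2=\Omega C_1$. Therefore $\|C_2\xi_1-\xi_2\|\le\frac32\kappa\delta$, and

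$$|\langle\xi_2,\xi_1-\xi_2\rangle|\le|\langle(1-C_2)\xi_2,\xi_1\rangle|+|\langle\xi_2,C_2\xi_1-\xi_2\rangle|\le3\kappa^2\delta.$$

The same bound holds with the indices exchanged. Adding the two bounds gives $\|\xi_1-\xi_2\|^2\le6\kappa^2\delta$.

Next, for $s=(l-r)/(l+r)$ and $|t|\le5$,

$$|(l/r)^{it}-1|\le20|s|.$$

For $|s|\le1/2$ this follows from $|\ln(l/r)|\le4|s|$, and otherwise it is trivial. Functional calculus now gives

$$\|\sigma^{it}\xi_1\beta^{-it}-\xi_1\|\le30\delta,\qquad\|\alpha^{it}\xi_2\beta^{-it}-\xi_2\|\le30\delta.$$

Hence

$$\|\alpha^{it}\xi\beta^{-it}-\sigma^{it}\xi\beta^{-it}\|\le60\delta+2\|\xi_1-\xi_2\|\le80\kappa\sqrt\delta.$$

Unitary invariance of the norm finishes the proof. ∎

Now fix a game. Let $n=|\mathcal Q|$ and $\mathcal V=\{0\}\sqcup(\mathcal Q\times[k])$. Define the rational constants

$$\lambda=n2^k,\qquad\theta=\frac1{8(n+1)},\qquad\eta=\frac\theta{3k^2},\qquad\delta=\Big(\frac\eta{41k^2\lambda}\Big)^2,\qquad K=\frac{k+1}{\delta^2}.$$

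A *configuration of dimension $d$* consists of arbitrary $d\times d$ matrices $(x_v)_{v\in\mathcal V}$ and positive definite $d\times d$ matrices $\sigma,\sigma',(\alpha_q)_{q\in\mathcal Q}$ satisfying

$$\sigma\le\alpha_q\le(1+\lambda)\sigma\quad(q\in\mathcal Q_A),\qquad\sigma'\le\alpha_r\le(1+\lambda)\sigma'\quad(r\in\mathcal Q_B).$$

Put $\xi_v=(L_\sigma+R_{\sigma'})^{-1/2}x_v$, and define

$$\begin{aligned}
T&=\sum_{v\in\mathcal V}\|\xi_v\|^2,\\
\mathrm{Win}&=\sum_{q,r,a,b}\mu(q,r)V(a,b|q,r)\operatorname{Re}\langle\xi_{q,a},\xi_{r,b}\rangle,\\
\mathrm{Pen}&=\sum_{q\in\mathcal Q}\Big\|\xi_0-\sum_a\xi_{q,a}\Big\|^2+\sum_{q\in\mathcal Q,\,a}\Pi(\sigma,\sigma';x_{q,a})\\
&\quad+\sum_{q\in\mathcal Q_A,\,a}\Pi(2^{-a}\alpha_q,\sigma';x_{q,a})+\sum_{r\in\mathcal Q_B,\,b}\Pi(\sigma,2^{-b}\alpha_r;x_{r,b}),\\
\Psi&=K\cdot\mathrm{Pen}+\tfrac34\|\xi_0\|^2-\mathrm{Win}.
\end{aligned}$$

**Proposition 7.**

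(a) If every strategy of dimension $d$ wins with probability at most $1/2$, then $\Psi\ge\theta T$ on every configuration of dimension $d$.

(b) If the game has value $1$, there is a configuration with $T>0$ and $\Psi\le-\theta T$. It can be chosen with $\sigma=\sigma'=\mathbb 1$ and $2\cdot\mathbb 1\le\alpha_q\le2^k\mathbb 1$ for all $q$.

*Proof.* (b) Take a strategy that wins with probability $w\ge7/8$. Set $\sigma=\sigma'=\mathbb 1$ and $\alpha_q=\sum_a2^ap_{q,a}$. Set

$$x_0=\psi,\qquad x_{q,a}=p_{q,a}\psi\quad(q\in\mathcal Q_A),\qquad x_{r,b}=\psi p_{r,b}\quad(r\in\mathcal Q_B).$$

Then $\mathrm{Pen}=0$, $\mathrm{Win}=w\|\xi_0\|^2$ and $T=(n+1)\|\xi_0\|^2>0$. So $\Psi\le-\|\xi_0\|^2/8=-\theta T$.

(a) By homogeneity we may assume $T=1$. Cauchy–Schwarz gives $|\mathrm{Win}|\le k$. If $\mathrm{Pen}\ge\delta^2$, then $\Psi\ge1\ge\theta$. So assume $\mathrm{Pen}<\delta^2$. Every summand of $\mathrm{Pen}$ is then at most $\delta^2$.

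Let $t=2\pi/(k\ln2)<5$ and $\zeta=2^{it}=e^{2\pi i/k}$. For $q\in\mathcal Q_A$, define the unitary $U_q=\sigma^{-it}\alpha_q^{it}$. Lemma 6, with $\alpha=2^{-a}\alpha_q$, $\beta=\sigma'$ and $\kappa=\lambda$, gives

$$\|U_q\xi_{q,a}-\zeta^a\xi_{q,a}\|\le80\lambda\sqrt\delta.$$

Partition the unit circle into $k$ equal half-open arcs centred at the points $\zeta^a$. Let $(p_{q,a})_a$ be the corresponding spectral projections of $U_q$. Every point outside the $a$-th arc has distance at least $2\sin(\pi/2k)\ge2/k$ from $\zeta^a$. Hence

$$\|(\mathbb 1-p_{q,a})\xi_{q,a}\|\le40k\lambda\sqrt\delta.$$

The same bound follows for $\|p_{q,a}\xi_{q,b}\|$ when $b\ne a$. Now

$$p_{q,a}\xi_0-\xi_{q,a}=p_{q,a}\Big(\xi_0-\sum_b\xi_{q,b}\Big)+\sum_{b\ne a}p_{q,a}\xi_{q,b}-(\mathbb 1-p_{q,a})\xi_{q,a},$$

and therefore

$$\|p_{q,a}\xi_0-\xi_{q,a}\|\le\delta+40k^2\lambda\sqrt\delta\le\eta.\tag{8}$$

Apply the same argument to the adjoints, with $\sigma$ and $\sigma'$ exchanged. It gives projective measurements $(p_{r,b})_b$ for $r\in\mathcal Q_B$ with

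$$\|\xi_0p_{r,b}-\xi_{r,b}\|\le\eta.\tag{9}$$

All the vectors compared in (8) and (9) have norm at most $1$. Thus $1=T\le(n+1)\|\xi_0\|^2+2nk\eta$, and so

$$\|\xi_0\|^2\ge\frac1{n+1}-2k\eta>0.$$

The matrix $\xi_0/\|\xi_0\|$ and these measurements form a strategy of dimension $d$. By the hypothesis, (8) and (9),

$$\mathrm{Win}\le\tfrac12\|\xi_0\|^2+2k^2\eta.$$

Therefore $\Psi\ge\frac14\|\xi_0\|^2-2k^2\eta\ge2\theta-3k^2\eta=\theta$. ∎

## 6. Realizing the inequality by two channels

**Proposition 8.** From a game one can compute rational channels $\mathcal B,\mathcal E$, both given by normalized pencils, with the following properties. If the value is at most $1/2$, then $\mathcal B\preceq\mathcal E$. If the value is $1$, then $\mathcal B\not\preceq\mathcal E$.

*Proof.* **Tests give configurations.** Take the alphabet

$$\mathcal Z=\{\circ\}\sqcup\mathcal Q\sqcup(\mathcal V\times\{1,2\}).$$

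Define scalar pencils by $s(X)=\sum_zX_z$ and $s_q(X)=s(X)+\lambda X_q$. A test $(\rho,\rho',X)$ determines the configuration

$$\sigma=s(\rho),\qquad\sigma'=s(\rho'),\qquad x_v=X_{v,1}+iX_{v,2},$$

$$\alpha_q=s_q(\rho)\quad(q\in\mathcal Q_A),\qquad\alpha_r=s_r(\rho')\quad(r\in\mathcal Q_B).$$

The required operator inequalities hold because $0\le\rho_q\le s(\rho)$, and likewise for $\rho'$.

A tilde will denote a quantity evaluated on the test $(\rho',\rho,X^\dagger)$. In particular, $\tilde x_v=(X_{v,1}-iX_{v,2})^\dagger$.

Expand each $\Pi$ in $\Psi$, and use $4\operatorname{Re}\langle\xi,\xi'\rangle=\|\xi+\xi'\|^2-\|\xi-\xi'\|^2$ in $\mathrm{Win}$. This gives an explicit finite sum

$$\Psi=\sum_jc_j\gamma_j,\qquad\gamma_j=\Gamma(f_j(\rho),g_j(\rho');\ell_j(X)).$$

Its data depend only on the game and have the following form.

- The $c_j$ are nonzero rationals.
- Each of $f_j,g_j$ is a rational multiple of $s$ or of some $s_q$, with factor at least $2^{-k}$.
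- $\ell_j(X)=\sum_ve_{jv}x_v$ with rational $e_{jv}$. We also write $\ell_j(X)=\sum_z\ell_{jz}X_z$, with $\ell_{jz}\in\mathbb Q(i)$.

Monotonicity of $\Gamma$ and Cauchy–Schwarz give

$$\sum_j|c_j|\gamma_j\le CT,\qquad\text{where }C=2^k\sum_{j,v}|c_j|e_{jv}^2.\tag{10}$$

**One pencil for each term.** Let $\nu=\min\{1/2,\theta/(4C)\}$. Choose a rational $\varepsilon>0$ with $\varepsilon|\ell_{jz}|\le\nu\min\{f_{jz},g_{jz}\}$ for all $j,z$. Let $M_j$ be the pencil with coefficients

$$\begin{pmatrix}f_{jz}&\varepsilon\ell_{jz}\\ \varepsilon\overline{\ell_{jz}}&g_{jz}\end{pmatrix}.$$

Then $M_j(\rho)$ lies between $1-\nu$ and $1+\nu$ times $f_j(\rho)\oplus g_j(\rho)$, and likewise for $\rho'$. The off-diagonal blocks of $M_j(X)$ are $\varepsilon\ell_j(X)$ and $\varepsilon\ell_j(X^\dagger)^\dagger$. Put $d_j=\Gamma[f_j]+\Gamma[g_j]\ge0$. The three properties of $\Gamma$ give

$$|\Gamma[M_j]-G_j|\le2\nu G_j,\qquad\text{where }G_j=d_j+\varepsilon^2(\gamma_j+\tilde\gamma_j).\tag{11}$$

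Define

$$M_+=\bigoplus_{c_j>0}c_jM_j\ \oplus\ \bigoplus_j2|c_j|(f_j\oplus g_j),\qquad M_-=\bigoplus_{c_j<0}|c_j|M_j,$$

and

$$\Delta_0=\Gamma[M_+]-\Gamma[M_-]=\sum_jc_j\Gamma[M_j]+2\sum_j|c_j|d_j.$$

We have $c_j-2\nu|c_j|+2|c_j|\ge0$ and $2\nu C\le\theta/2$. So (10) and (11) imply

$$\Delta_0\ge\varepsilon^2\Big[\Psi+\tilde\Psi-\frac\theta2(T+\tilde T)\Big].\tag{12}$$

If all $d_j$ and all $\tilde x_v$ vanish, they also imply

$$\Delta_0\le\varepsilon^2\Big[\Psi+\frac\theta2T\Big].\tag{13}$$

**Normalization.** Let $\tau_\pm$ be the scalar pencils whose coefficients are the traces of the coefficients of $M_\pm$. Both are linear combinations of $s$ and the $s_q$. Choose an integer $\Lambda$ larger than all their coefficients, and set

$$\begin{aligned}
\mathcal B&=\frac1{2\Lambda}\big[M_-\oplus(\Lambda s-\tau_-)\oplus\Lambda s\big],\\
\mathcal E&=\frac1{2\Lambda}\big[M_+\oplus(\Lambda s-\tau_-)\oplus(\Lambda s+\tau_--\tau_+)\big].
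\end{aligned}$$

These are normalized pencils over $\mathbb Q(i)$.

They are also rational channels. By the $LDL^\dagger$ decomposition and the four-square theorem, each coefficient can be written effectively as a finite sum of matrices $|v\rangle\langle v|$ with $v$ over $\mathbb Q(i)$. The corresponding matrices $|v\rangle\langle z|$ are Kraus operators.

On balanced tests $\Gamma[s]=0$, so

$$2\Lambda\,\Delta=\Delta_0+\Gamma[\Lambda s+\tau_--\tau_+]\ge\Delta_0.\tag{14}$$

**Value at most $1/2$.** Proposition 7(a) gives $\Psi\ge\theta T$ and $\tilde\Psi\ge\theta\tilde T$. By (12) and (14), $\Delta\ge0$ on every balanced test. Theorem 5 gives $\mathcal B\preceq\mathcal E$.

**Value $1$.** Take the configuration of Proposition 7(b). Put $\rho_q=(\alpha_q-\mathbb 1)/\lambda$ for $q\in\mathcal Q$. These matrices are positive definite. So is $\mathbb 1-\sum_q\rho_q$, because $\lambda=n2^k$. Divide this remainder equally among the other letters, and put $\rho'=\rho$. Finally set

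$$X_q=0,\qquad X_{v,1}=x_v/2,\qquad X_{v,2}=-ix_v/2,\qquad X_\circ=-\sum_v(X_{v,1}+X_{v,2}).$$

This balanced test determines the chosen configuration, and all $\tilde x_v$ vanish. Since $s(X)=s_q(X)=0$, all $d_j$ vanish, as does the $\Gamma$ term in (14). By (13),

$$2\Lambda\,\Delta=\Delta_0\le-\varepsilon^2\theta T/2<0.$$

Theorem 5 gives $\mathcal B\not\preceq\mathcal E$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Given $\mathsf M$, compute the game of (F3), then the pair $\mathcal B,\mathcal E$ of Proposition 8, and then the channel $\mathcal K_{\mathsf M}$ of Theorem 4. This channel has the stated properties. Hence both positivity problems are RE-hard.

They also lie in RE. By (F1) and continuity, a positive capacity is witnessed by some block length and some input state over $\mathbb Q(i)$. Such witnesses can be enumerated, and their entropies can be computed to any precision. ∎

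**Proof of Corollary 2.** Part 1 holds because the non-halting machines are not recursively enumerable. Part 4 follows from Proposition 8 and (F3).

For part 2, suppose $Q^{(1)}(\mathcal K_{\mathsf M}^{\otimes m})>0$. By (F1), this violates (2) for $\mathcal K_{\mathsf M}^{\otimes m}$ and its complement, with $F$ trivial and $R$ no larger than the input. We follow the proof of the zero-capacity case backwards and track dimensions.

- The chain in Lemma 3(b) gives a violation of $\mathcal N\preceq\mathcal N^c$ in which $F$ consists of outputs of the other tensor factors.
- Equation (3) gives a violation of $\mathcal B\preceq\mathcal E$, with side system either $F$ or a minimal purifying system $G$.
- The averaging in Lemma 3(a) shows that $h$ is nonconvex once $R$ is adjoined to this side system.
- Equations (6) and (5) give a balanced test of that dimension with $\Delta<0$.
- Equations (14) and (12), with Proposition 7(a), give a strategy of that dimension that wins with probability greater than $1/2$.

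The final dimension is bounded by a computable function of $\mathsf M$ and $m$. If $f$ existed, we could therefore compute a number $d(\mathsf M)$ such that $\mathsf M$ halts exactly when some strategy of dimension at most $d(\mathsf M)$ wins with probability greater than $1/2$. This is a first-order statement over the real field, so it is decidable by Tarski's theorem. That contradicts undecidability of the halting problem.

For part 3, let $\chi$ be the Choi state of $\mathcal K_{\mathsf M}$. Its entries lie in $\mathbb Q(i)$. Communication goes from Alice, who holds the reference, to the holder of the output. We use two results of Devetak and Winter [14]:

- One-way distillable entanglement is at least the coherent information.
- One-way distillable key is the regularized supremum of $I(Z;B^m|Z')-I(Z;E^m|Z')$, where $Z,Z'$ are classical variables obtained by measuring Alice's systems.

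Suppose $\mathsf M$ does not halt. Conditioned on each value of $Z'$, Alice's measurement prepares an input ensemble for $\mathcal K_{\mathsf M}^{\otimes m}$. The difference above is therefore nonpositive by Lemma 3(b). So the one-way distillable key is zero, and hence so is the one-way distillable entanglement.

Suppose $\mathsf M$ halts. Some pure input to $\mathcal K_{\mathsf M}^{\otimes m}$ has positive coherent information. Alice obtains the corresponding output state from $\chi^{\otimes m}$ with positive probability by a local filter, and announces when she succeeds. So the one-way distillable entanglement is positive, and hence so is the key. ∎
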